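\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem \ref{thm:main}}
\newtheorem*{maincorollary}{Corollary \ref{cor:three}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sep}{Sep}

\begin{document}

\title[Convex cocompact representations of groups with cusps]{Convex cocompact representations of special groups with cusps, and a stable converse to Benoist's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

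\begin{abstract}
Islam and Zimmer, extending a theorem of Benoist, showed that if the fundamental group of a closed irreducible non-geometric $3$-manifold is convex cocompact in a real projective space, then every piece of its geometric decomposition is hyperbolic. We prove the converse. More generally, we determine which virtually compact special groups that are hyperbolic relative to virtually abelian subgroups are convex cocompact. The only obstruction is that each cusp group must act geometrically on a simplex, and the representations can be taken integral. This applies to all cusped hyperbolic $3$-manifolds, to arithmetic hyperbolic manifolds with torus cusps in every dimension, and to limit groups.
\end{abstract}

\maketitle

\section{Introduction}

A discrete group of hyperbolic isometries which contains $\Z^2$ has a cusp, so it cannot act cocompactly on a convex set. Projective geometry is more flexible. A free abelian group can act by diagonal matrices, with compact quotient, on a simplex properly embedded in a convex domain. Benoist \cite{Benoist} showed that such triangles cut a closed indecomposable convex projective $3$-manifold along tori and Klein bottles into pieces which are topologically finite-volume hyperbolic manifolds. In the classification of Ballas, Cooper, and Leitner \cite{BCL}, the ends of these pieces are cusps of diagonalizable type.

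It has proved difficult to decide which manifolds carry such cusps. Ballas and Marquis \cite{BM} deformed hyperbolic cusps by bending. Bobb \cite{Bobb} bent arithmetic manifolds along orthogonal hypersurfaces and realized every type except the diagonalizable one. Ballas, Danciger, and Lee \cite{BDL} obtained diagonalizable cusps for $3$-manifolds satisfying a cohomological condition, and asked whether the converse of Benoist's theorem holds. Other families are due to Blayac and Viaggi \cite{BV} in dimension three and to Choi, Lee, and Marquis \cite{CLM} in a bounded range of dimensions; see \cite{RSS} for a recent account.

The question has a natural form in which the dimension of the projective space is free. The holonomy groups of closed convex projective manifolds, and of Benoist's pieces, are \emph{convex cocompact} in the sense of Danciger, Gu\'eritaud, and Kassel \cite{DGK}. Islam and Zimmer \cite{IZ3} proved that Benoist's restriction persists for convex cocompact representations of non-geometric $3$-manifold groups in all dimensions. One therefore asks which groups with cusps have convex cocompact representations.

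For groups without cusps there is a broad answer. Douba, Fl\'echelles, Weisman, and Zhu \cite{DFWZ} proved that hyperbolic virtually compact special groups admit Anosov representations, and such groups are convex cocompact by \cite{DGK}. With cusps, the constructions known to us are the families above, reflection groups \cite{DGKLM}, and combinations of existing examples \cite{DGK2}. In this paper we give a complete answer for virtually compact special groups. Call a virtually abelian group of rank $k$ \emph{simplicial} if its finite linear holonomy group preserves a $k$-simplex centered at the origin (Definition \ref{def:simplicial}). Abelian groups and the Klein bottle group are simplicial.

\begin{maintheorem}
Let $G$ be hyperbolic relative to virtually abelian subgroups of rank at least two, and not itself virtually abelian. Suppose that $G$ is virtually compact special, or is a non-uniform arithmetic lattice in $\PO(n,1)$ with $n\geq3$. The following are equivalent.
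\begin{enumerate}
\item $G$ is isomorphic to a convex cocompact subgroup of $\PGL(d,\R)$ for some $d$.
\item The same holds with a subgroup of $\PGL(d,\Z)$.
\item Every cusp group of $G$ is simplicial.
\end{enumerate}
These conditions always hold for some finite-index subgroup of $G$.
\end{maintheorem}

In particular, the converse of Benoist's theorem holds once the dimension is allowed to grow, for all pieces and all gluing maps, without passing to a cover.

\begin{maincorollary}
Let $M$ be a closed orientable irreducible $3$-manifold which is not geometric. Then $\pi_1M$ is isomorphic to a convex cocompact subgroup of some $\PGL(d,\R)$ if and only if every piece of the geometric decomposition of $M$ is hyperbolic.
\end{maincorollary}

We attach a reflection to each member of a system of walls in $G$, and multiply the reflections met along a path. Crossing walls receive commuting matrices, as in the iterated bending of \cite{Bobb}. This way of combining the work of Haglund and Wise \cite{HW} with Vinberg's reflection groups \cite{Vinberg} is the starting point of \cite{DFWZ}. The walls of a cocompact cubulation do not suffice for us. They cross a cusp of rank $k$ in only $k$ directions, and the resulting weights span a cross-polytope where a simplex is needed. We therefore build walls of arbitrary slope, by bending hyperplanes in the spirit of Fioravanti and Hagen \cite{FH}, and we choose a very asymmetric Cartan matrix so that exactly $k+1$ weights dominate. The matrices are then estimated by sums over chains of walls. These estimates are modelled on Ancona's inequalities for Green functions \cite{Ancona}. When there are no cusps, they give another proof that the groups considered in \cite{DFWZ} admit Anosov representations. The construction gives no control on $d$, and it does not address the existence of three-dimensional projective structures.

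\section{Background}

Throughout, $G$ is a finitely generated group which is not virtually abelian and is hyperbolic relative to a finite, possibly empty, collection of virtually abelian subgroups of rank at least two. Their conjugates are the \emph{cusp groups}. We write $\lesssim$ and $\asymp$ for inequality and equality up to positive multiplicative constants.

\subsection{Convex projective domains}
Let $\Omega\subset P(\R^d)$ be a properly convex open set, preserved by an infinite discrete group $\Gamma$. The \emph{convex core} is the intersection of $\Omega$ with the convex hull of the accumulation points in $\partial\Omega$ of all $\Gamma$-orbits in $\Omega$. The group $\Gamma$ is \emph{convex cocompact} if, for some such $\Omega$, the core is non-empty and has compact quotient \cite{DGK}.

\begin{theorem}[Islam--Zimmer, Theorems 1.7 and 1.8 of \cite{IZ}]\label{thm:IZ}
If $G$ is convex cocompact, then each abelian subgroup of rank at least two preserves a unique maximal properly embedded simplex $S$ of dimension at least two in the core. The stabilizer of $S$ is virtually $\Z^{\dim S}$ and acts cocompactly on $S$.
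\end{theorem}

\subsection{Relative hyperbolicity}
Fix a Cayley graph of $G$, with metric $\dist$. A \emph{flat} is a left coset $F$ of a peripheral subgroup. Let $\Gamma_F$ be its stabilizer, $A_F$ a normal free abelian subgroup of finite index in $\Gamma_F$, and $E_F=A_F\otimes\R$. The group $\Gamma_F$ acts on $E_F$ as a crystallographic group, possibly with finite kernel. We identify $F$ with $E_F$ by an equivariant quasi-isometry, and we make these choices compatibly with the action of $G$.

A vertex of a geodesic is \emph{deep} if the geodesic continues for a distance $\nu$ on both sides of it inside the $\mu$-neighborhood of a flat. Otherwise it is \emph{transient}. For suitable constants $\mu,\nu,\delta$ the following standard facts hold \cite{Hruska,Sisto1,Sisto2}. They also hold in any connected graph on which a finite-index subgroup of $G$ acts geometrically.

\begin{itemize}
\item[(R1)] In a geodesic triangle, a transient vertex of one side is within $\delta$ of a transient vertex of another. A run of consecutive deep vertices lies in the $\mu$-neighborhood of a single flat.
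\item[(R2)] The nearest point projection $\pr_F$ is coarsely well defined and coarsely Lipschitz, and we choose it equivariantly. It maps every other flat to a set of diameter at most $\delta$. If $\dist(\pr_Fx,\pr_Fy)\geq\delta$, every geodesic from $x$ to $y$ has transient vertices within $\delta$ of $\pr_Fx$ and of $\pr_Fy$.
\item[(R3)] A subgroup is relatively quasiconvex if and only if the transient vertices of geodesics joining points of an orbit stay a bounded distance from that orbit. Undistorted subgroups are relatively quasiconvex. A relatively quasiconvex subgroup $K$ has infinite intersection with $\Gamma_F$ for only finitely many $K$-orbits of flats.
\end{itemize}

From now on \emph{quasiconvex} means relatively quasiconvex. Let $G\cup\partial G$ be the Bowditch compactification. Each $\xi\in\partial G$ is either the parabolic point $p_F$ of a flat, or is \emph{conical}. In the latter case there are $h_m\in G$ such that $h_m^{-1}$ and $h_m^{-1}\xi$ converge to distinct points of $\partial G$.

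\begin{itemize}
\item[(R4)] A sequence $x_n$ converges to $p_F$ if and only if $\pr_Fx_n$ leaves every bounded set. Sequences $x_n,y_n$ converging to points of $\partial G$ have distinct limits if and only if the geodesics $[x_n,y_n]$ have transient vertices in a fixed bounded set.
\item[(R5)] The compactification is the completion of $G$ for a path metric $\dist_\infty$ on the Cayley graph, in which the lengths of the edges tend to zero.
\end{itemize}

The metric in (R5) is a Floyd metric. By \cite{Gerasimov,GP}, the Floyd boundary maps onto $\partial G$, injectively over conical points, and the fiber over $p_F$ is the Floyd boundary of $\Gamma_F$. That fiber is a point because the rank is at least two. For (R4) see also \cite{GP2}.

\subsection{Separability}
A subset of $G$ is \emph{separable} if it is closed in the profinite topology. We say that $G$ is \emph{QCERF} if its quasiconvex subgroups are separable. A group is \emph{virtually compact special} if a finite-index subgroup is the fundamental group of a compact special cube complex \cite{HW}. We use this hypothesis only through the cocompact action on a CAT(0) cube complex and the following theorem.

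\begin{theorem}\label{thm:separable}
If $G$ is virtually compact special \cite{CDW}, or is a non-uniform arithmetic lattice in $\PO(n,1)$ \cite{BHW}, then $G$ is QCERF. If $G$ is QCERF, then every double coset $KgK'$ of quasiconvex subgroups is separable \cite{MM}.
\end{theorem}

These statements use our standing assumption on the cusp groups. We also need a combination theorem.

\begin{theorem}[Mart\'inez-Pedroza \cite{MP}]\label{thm:MP}
Let $K$ be quasiconvex and let $F$ be a flat. If $K\cap\Gamma_F\leq\Gamma'\leq\Gamma_F$ and all elements of $\Gamma'\setminus K$ are sufficiently long, then $\langle K,\Gamma'\rangle$ is quasiconvex and equals $K*_{K\cap\Gamma_F}\Gamma'$. Each of its infinite maximal parabolic subgroups is conjugate, within it, to $\Gamma'$ or to a maximal parabolic subgroup of $K$.
\end{theorem}

Subgroups of $\Gamma_F$ are separable in $\Gamma_F$, so $\Gamma'$ can be taken of finite index in $\Gamma_F$.

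\section{Cusp groups and convex cocompactness}

\begin{definition}\label{def:simplicial}
A cusp group $\Gamma_F$ of rank $k$ is \emph{simplicial} if it permutes a set of $k+1$ linear functionals which span $E_F^*$ and sum to zero.
\end{definition}

For a given permutation action, equivariance and the vanishing of the sum are rational linear conditions. Hence the functionals can always be taken rational.

The \emph{weights} of a representation of a finite-index subgroup $A\leq A_F$ are the functionals $\log|\chi|\in E_F^*$, where $\chi$ runs over its eigenvalue characters, counted with multiplicity.

\begin{lemma}\label{lem:necessary}
If $G$ is convex cocompact, its cusp groups are simplicial.
\end{lemma}

\begin{proof}
Let $S$ be the simplex which Theorem \ref{thm:IZ} associates to $A_F$. By uniqueness $\Gamma_F$ preserves $S$. The stabilizer of $S$ is virtually abelian, so it equals $\Gamma_F$, and $\dim S=k$. A finite-index subgroup of $A_F$ is diagonal on the span of $S$. Its $k+1$ weights there, normalized to have sum zero, span $E_F^*$ and are permuted by $\Gamma_F$.
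\end{proof}

In the other direction we use the following criterion. It is close in spirit to Weisman's dynamical characterization of convex cocompactness \cite{Weisman}.

\begin{proposition}\label{prop:criterion}
Let $\rho:G\to\GL(d,\R)$ have determinant $\pm1$ and preserve a non-empty open convex cone $\mathcal C$ whose closure contains no line. Write $|g|=\|\rho(g)\|$. Suppose the following.
\begin{enumerate}
\item[(a)] $|g|\to\infty$ as $g\to\infty$.
\item[(b)] For distinct $\xi,\zeta\in\partial G$ there is $c>0$ such that $|x^{-1}y|\geq c\,|x^{-1}|\,|y|$ for all $x\in G$ near $\xi$ and $y\in G$ near $\zeta$.
\item[(c)] If $g_n$ converges to a conical point, every limit of $\rho(g_n)/|g_n|$ has rank one.
\item[(d)] For each flat $F$, the convex hull of the weights of $A_F$ is a simplex of full dimension. Its vertices have multiplicity one, and all other weights lie in its interior.
\end{enumerate}
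Then the image of $G$ in $\PGL(d,\R)$ is convex cocompact.
\end{proposition}

\begin{proof}
The image is discrete by (a). We omit $\rho$ from the notation. Fix $u\in\mathcal C$ and a basis $\phi_1,\dots,\phi_d$ of functionals which are positive on $\overline{\mathcal C}\setminus\{0\}$. Since $u$ is an interior point, $\phi_j(gu)\asymp|g|$. For $\xi\in\partial G$, let $\Lambda_\xi$ and $\Lambda^*_\xi$ be the sets of limits of $g_nu/\|g_nu\|$ and of $\phi_jg_n^{-1}/\|\phi_jg_n^{-1}\|$ as $g_n\to\xi$. Their unions $\Lambda$ and $\Lambda^*$ are compact, and (b) gives
\begin{equation}\label{eq:transverse}
\phi(x)>0\qquad\text{for }\phi\in\Lambda_\xi^*,\ x\in\Lambda_\zeta,\ \xi\neq\zeta.
\end{equation}
Let $\Phi$ be the compact set consisting of $\Lambda^*$ and all the functionals $\phi_jg/\|\phi_jg\|$. Let $\tilde\Omega$ be the cone on which every member of $\Phi$ is positive. It is open and invariant, it contains $\mathcal C$, and its projectivization $\Omega$ is properly convex. For fixed $y\in\tilde\Omega$, compactness gives
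\begin{equation}\label{eq:interior}
\phi(y)\gtrsim\|\phi\|\qquad\text{for }\phi\in\R_{>0}\Phi.
\end{equation}
Taking $\phi=\phi_jg$, we get $\|gy\|\asymp|g|$.

We claim that if $g_n\to\xi$, every limiting direction of $g_ny$ lies in the convex cone generated by $\Lambda_\xi$. For conical $\xi$ this follows from (c). Let $\xi=p_F$, and let $A\leq A_F$ be the subgroup of squares. Let $e_i\otimes e_i^*$ be the spectral projections for the vertex weights $\lambda_0,\dots,\lambda_k$. Each is a limit of positive multiples of the powers of an element of $A$. We may therefore take $e_i\in\R_{>0}\Lambda_\xi$ and $e_i^*\in\R_{>0}\Lambda_\xi^*$.

Write $g_n=\gamma_nh_n$ with $\gamma_n\in A$ and $\pr_Fh_n$ bounded. Then $\gamma_n\to\infty$, and along a subsequence $h_n$ is constant or converges to a point other than $\xi$. By (d), along a further subsequence,
$$\gamma_n/|\gamma_n|\longrightarrow\sum c_i\,e_i\otimes e_i^*,\qquad c_i\geq0\text{ not all zero}.$$
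By \eqref{eq:interior} and \eqref{eq:transverse}, $e_i^*(h_ny)\gtrsim\|e_i^*h_n\|\gtrsim e_i^*(h_nu)\gtrsim|h_n|$ for every $i$. So $g_ny/(|\gamma_n||h_n|)$ accumulates only at non-zero non-negative combinations of the $e_i$. This proves the claim, and it shows that $\Lambda_\xi$ consists of such combinations. Similarly, $\phi_j(h_n^{-1}e_i)\gtrsim|h_n^{-1}|$ shows that $\Lambda^*_\xi$ consists of non-zero non-negative combinations of the $e_i^*$.

Let $\mathcal K$ be the closed convex cone generated by $\Lambda$. By the claim, the convex core is the projectivization of $\mathcal K\cap\tilde\Omega$. It is non-empty, since by \eqref{eq:transverse} it contains the sum of two vectors lying over distinct points of $\partial G$. Each orbit in $\tilde\Omega$ has a vector of least norm. It therefore suffices to show that the compact set
$$\mathcal D=\{x\in\mathcal K:\ \|x\|=1\text{ and }\|gx\|\geq1\text{ for all }g\in G\}$$
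is contained in $\tilde\Omega$.

Suppose that $x\in\mathcal D\setminus\tilde\Omega$. Then $\phi(x)=0$ for some $\xi$ and some $\phi\in\Lambda_\xi^*$. By \eqref{eq:transverse}, $x$ is a finite positive combination of vectors in $\Lambda_\xi$. If $\xi=p_F$, then $x$ is a combination of a proper subset of the $e_i$. The weights sum to zero, so the origin is interior to their convex hull. Hence some $\gamma\in A$ has $\lambda_i(\gamma)<0$ for all $i$ in that subset, and $\gamma^nx\to0$. If $\xi$ is conical, take $h_m$ as in the definition. For $g_n\to\xi$, condition (b) applied to $h_m^{-1}$ and $h_m^{-1}g_n$ gives $|g_n|\geq c|h_m||h_m^{-1}g_n|$, provided $m$ is large and $n$ is large in terms of $m$. Thus $\|h_m^{-1}x'\|\lesssim1/|h_m|$ for all $x'\in\Lambda_\xi$, and $h_m^{-1}x\to0$. Both cases contradict $x\in\mathcal D$.
\end{proof}

\section{Walls}

For a partition $W$ of $G$ into two non-empty \emph{sides}, let $\partial W$ be the set of endpoints of the edges joining the two sides.

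\begin{definition}
The partition $W$ is a \emph{wall} if its stabilizer is quasiconvex and has finitely many orbits in $\partial W$. A \emph{wall system} is a union of finitely many $G$-orbits of walls.
\end{definition}

The distance between $W$ and $W'$ is $\dist(\partial W,\partial W')$. In a wall system each vertex lies in only finitely many of the sets $\partial W$. So the pairs of walls at distance at most $R$ fall into finitely many orbits. Two distinct walls \emph{cross} if each side of one meets each side of the other, and are \emph{nested} otherwise. A wall $U$ is \emph{between} $W$ and $W'$ if they have sides with $W^-\subsetneq U^-\subsetneq W'^-$. The \emph{far side} of a wall is the side not containing $1$.

\begin{lemma}\label{lem:small}
Let $\W$ be a wall system and $\eta>0$. For all but finitely many $W\in\W$, the union of $\partial W$ and the far side of $W$ has $\dist_\infty$-diameter less than $\eta$.
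\end{lemma}

\begin{proof}
If the walls $W_n$ are distinct, the sets $\partial W_n$ leave every bounded set. By (R3) and (R4) they cannot contain sequences with distinct limits, so their diameters tend to zero. Given $\epsilon>0$, use (R5) to choose a finite connected subgraph containing $1$ to which every vertex is joined by a path of $\dist_\infty$-length less than $\epsilon$. For large $n$ this subgraph misses $\partial W_n$. The far side of $W_n$ then lies within $\epsilon$ of $\partial W_n$.
\end{proof}

The \emph{direction} $L_F(W)$ of a wall at a flat is the rational subspace of $E_F$ spanned by the stabilizer of $W$ in $A_F$. A \emph{slope} is a functional of norm one on $E_F$ with rational kernel.

\begin{lemma}\label{lem:flat}
Let $\W$ be a wall system. Only finitely many directions occur at each flat. There is $C$ such that, for all $W\in\W$ and all $F$, the set $\pr_F(\partial W)$ is within Hausdorff distance $C$ of a translate $L$ of $L_F(W)$, and one of the following holds.
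\begin{enumerate}
\item $W$ is \emph{dense}: $L=E_F$. Only finitely many walls are dense at $F$.
\item $W$ is a \emph{cut} of slope $\omega$ and position $t$: we have $L=\{\omega=t\}$, and the sets $\{\omega\circ\pr_F<t-C\}$ and $\{\omega\circ\pr_F>t+C\}$ lie on opposite sides of $W$.
\item $W$ is \emph{shallow}: $L\neq E_F$, and one side of $W$, the \emph{large side}, contains every vertex whose projection is more than $C$ from $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\pr_F(\partial W)$ has diameter at most $2\delta$, then $L_F(W)=0$. Otherwise (R2) and (R3) show that it lies in a uniform neighborhood of $\partial W$. There are finitely many orbits of pairs $(W,F)$ of the second kind. For each of them, the common stabilizer has finitely many orbits in the intersection of $F$ with that neighborhood. This proves the statements about directions, Hausdorff distance and dense walls.

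Every vertex is joined to its projection by a path whose projection is uniformly bounded. After enlarging $C$, two vertices which project to the same component of the complement of the $C$-neighborhood of $L$ are therefore joined by a path missing $\partial W$. There is one such component if $L$ has codimension at least two, and there are two if it has codimension one.
\end{proof}

We record two consequences. A point $x\in F$ lies outside the large side of only boundedly many shallow walls, since each of these separates $x$ from a nearby point. Also, the boundary of a cut passes uniformly close to every point of its hyperplane $L$. So there is $C_1$ with the following property.
\begin{itemize}
\item[$(*)$] At most $C_1(\ell+1)$ cuts of a given slope have position in an interval of length $\ell$, and any two of them are at distance at most $C_1(\ell+1)$.
\end{itemize}

\begin{definition}\label{def:ample}
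A wall system $\W$ is \emph{ample} if it satisfies the following.
\begin{enumerate}
\item It contains the walls having a single vertex as one side.
\item For every $m$, any two sufficiently distant walls of $\W$ have at least $m$ walls of $\W$ between them.
\item Each flat $F$ of rank $k$ has a $\Gamma_F$-invariant set of $k+1$ \emph{preferred} slopes. Their convex hull contains the origin in its interior, and each is the slope of a cut in $\W$.
\end{enumerate}
\end{definition}

We choose the preferred slopes $G$-equivariantly. Ample systems are constructed in Section \ref{sec:existence}. In the next two sections we assume that $G$ is QCERF and that $\W$ is ample, and all walls belong to $\W$.

\section{Iterated reflection}\label{sec:reflection}

\subsection{The representation}
Fix finitely many $G$-orbits of ordered pairs of nested walls, called \emph{marked} pairs, and an integer $\tau\geq8$. Call two walls \emph{close} if they are at distance at most $R$. Take $R$ so large that marked pairs are close, and so are all pairs with at most one wall between them. In particular crossing walls are close. The marked pairs, $R$ and $\tau$ will be specified in Section \ref{sec:cusps}.

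The orbits of pairs of walls correspond to double cosets of their stabilizers. By Theorem \ref{thm:separable}, there is a normal subgroup $N$ of finite index such that the finitely many double cosets of close pairs remain distinct in $G/N$. The \emph{color} of a wall is its $N$-orbit. Thus two close ordered pairs with the same colors lie in the same $G$-orbit. In particular, distinct walls of the same color are not close, so they are nested.

For close walls put
$$B(W,W')=\begin{cases}-2&\text{if }W=W',\\ 0&\text{if }W\text{ and }W'\text{ cross},\\ \tau&\text{if }(W,W')\text{ is marked},\\ 8&\text{otherwise.}\end{cases}$$
This depends only on the colors. Extend $B$ by zero to the remaining pairs of colors, and regard it as a $G$-invariant function on all pairs of walls. It is negative only when the colors agree.

Let $\R^d$ have a basis $(v_i)$ indexed by the colors, and give it the $\ell^1$ norm. Define functionals and matrices by
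$$\alpha_i(v_j)=B(i,j),\qquad s_i=1+v_i\otimes\alpha_i .$$
We write $v_W,\alpha_W,s_W$ for the objects attached to the color of $W$. Each $s_W$ is an integral reflection, and the reflections of crossing walls commute.

Following Sageev \cite{Sageev}, an \emph{orientation} is a choice of one side of each wall such that no two chosen sides are disjoint and only finitely many far sides are chosen. Each element of $G$ defines an orientation. For orientations $x,y$, let $\Sep(x,y)$ be the finite set of walls on which they differ, ordered by inclusion of the sides chosen by $x$. Incomparable members cross. For $P\subset\Sep(x,y)$, the product
$$T_P=s_{W_1}\cdots s_{W_n}$$
is therefore the same for all listings of $P$ compatible with the order. Write $T(x,y)=T_{\Sep(x,y)}$.

\begin{lemma}\label{lem:cocycle}
For any three orientations, $T(x,y)T(y,z)=T(x,z)$. The same holds if the products are restricted to any fixed subset of $\W$.
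\end{lemma}

\begin{proof}
Let $P_x$ be the set of walls on which $x$ differs from both $y$ and $z$, ordered from $x$, and define $P_y,P_z$ likewise. Then $\Sep(x,y)=P_x\sqcup P_y$. No member of $P_y$ is below a member of $P_x$, since $z$ would then choose two disjoint sides. Hence $T(x,y)=T_{P_x}T_{P_y}^{-1}$, and similarly for the other two pairs.
\end{proof}

Let $\sigma(g)$ be the matrix by which $g$ permutes the colors. Since $\sigma(g)T(x,y)\sigma(g)^{-1}=T(gx,gy)$, the formula
$$\rho(g)=T(1,g)\,\sigma(g)$$
defines a representation $\rho:G\to\GL(d,\Z)$.

\subsection{Sums over chains}
In this subsection constants may depend on $B$. For $P\subset\Sep(x,y)$ and $W,U\in P$, put
$$Z_P(W,U)=\sum B(W_0,W_1)\cdots B(W_{r-1},W_r),\qquad x^P_U=\sum_{W\in P}Z_P(W,U)\,v_W .$$
The first sum is over chains $W=W_0<\dots<W_r=U$ in $P$, and $Z_P(U,U)=1$. Expanding the product, and recalling that $B$ vanishes on incomparable pairs, we obtain
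\begin{equation}\label{eq:expand}
T_P=1+\sum_{U\in P}x_U^P\otimes\alpha_U .
\end{equation}
Sorting chains according to whether they contain a wall $V\neq U$ gives
\begin{equation}\label{eq:delete}
\begin{split}
Z_P(W,U)&=Z_P(W,V)Z_P(V,U)+Z_{P\setminus V}(W,U)\qquad(W\neq V),\\
x^P_U&=Z_P(V,U)\,x_V^P+x_U^{P\setminus V}.
\end{split}
\end{equation}

Call $P$ \emph{convex} if it contains every wall between two of its members. The set $\Sep(x,y)$ is convex. Call $P$ \emph{admissible} if $B(W,W')\geq8$ whenever $W'$ is an immediate successor of $W$ in $P$. By the choice of $R$, a convex set is admissible. It remains admissible after deleting one wall, or any subset of a chain $V_1<\dots<V_m$ which has a wall between each two consecutive terms.

\begin{lemma}\label{lem:positive}
Let $P$ be admissible and $W<U$ in $P$. Then $Z_P(W,U)\geq B(W,U)$, and
\begin{align*}
Z_P(W,U)&\geq2Z_P(W',U)\geq2&&\text{for }W<W'\leq U,\\
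Z_P(W,U)&\geq2Z_P(W,U')&&\text{for }W\leq U'<U.
\end{align*}
\end{lemma}

\begin{proof}
Fix $U$ and use downward induction on $W$ in the recursion
$$Z_P(W,U)=\sum_{W<W'\leq U}B(W,W')Z_P(W',U).$$
Let $z$ be the largest of the numbers $Z_P(W',U)$ on the right. By induction it is attained at an immediate successor of $W$, which contributes at least $8z$. Negative terms come only from walls of the color of $W$. These form a chain along which $Z_P(\cdot,U)$ at least halves at each step, so together they contribute at least $-4z$. Hence $Z_P(W,U)\geq4z$.

If $U$ is an immediate successor of $W$, then $Z_P(W,U)=B(W,U)$. Otherwise a positive term $B(W,U)$ is additional to the terms just counted. The last inequality follows by reversing the order and transposing $B$.
\end{proof}

For admissible $P$ the vectors $x_U^P$ are thus non-negative, and $\|x_U^P\|\geq2\|x^P_{U'}\|$ when $U'<U$. Each color class is a chain, so sums over $P$ are dominated by $d$ geometric series. Let $u=\sum_i v_i$. Every wall is close to, and nested with, a wall cutting off a single vertex, so $\alpha_i(u)\geq6$ for all $i$. Applying \eqref{eq:expand}, and evaluating at $u$ for the lower bound, we find for non-empty admissible $P$ that
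\begin{equation}\label{eq:norm}
\|T_P\|\asymp\sum_U\|x^P_U\|\asymp\max_U\|x_U^P\|\asymp\max_{W,U}Z_P(W,U)\geq2^{|P|/d-1}.
\end{equation}

A \emph{$D$-break} of $P$ consists of a downward closed set $P^-$ and an upward closed set $P^+$ such that every member of $P^-$ is below every member of $P^+$, and at most $D$ members of $P$ lie in neither. Then $T_P$ is the product of $T_{P^-}$, at most $D$ reflections, and $T_{P^+}$.

\begin{lemma}\label{lem:multiply}
If a convex set $P$ has a $D$-break, then $\|T_P\|\gtrsim\|T_{P^-}\|\,\|T_{P^+}\|$, with a constant depending only on $B$ and $D$.
\end{lemma}

\begin{proof}
This is clear if $P^-$ or $P^+$ is empty. Otherwise, for $V\in P^-$ and $W\leq U$ in $P^+$, equation \eqref{eq:delete} and Lemma \ref{lem:positive} give
$$\|x_U^P\|\geq\|x_V^P\|\,Z_P(V,U)\geq\|x_V^{P^-}\|\,Z_{P^+}(W,U).$$
Now take maxima and use \eqref{eq:norm}.
\end{proof}

The next proof is a form of Doeblin's contraction argument for Markov chains.

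\begin{lemma}\label{lem:rank}
Let $P_n$ be convex sets and fix $D$. Suppose that for every $M$ there is $M'$ such that, for all large $n$, the set $P_n$ has a $D$-break with $M\leq|P^-|\leq M'$. Then every limit of $T_{P_n}/\|T_{P_n}\|$ has rank one.
\end{lemma}

\begin{proof}
Fix $m$. For large $n$, choose $D$-breaks $(P_j^-,P_j^+)$ of $P=P_n$, for $1\leq j\leq m$, whose sizes $|P_j^-|$ are positive, bounded independently of $n$, and rapidly increasing in $j$. Let $V_j\in P_j^-$ maximize $\|x_V^P\|$. The norm of $x_V^P$ is bounded in terms of the number of walls below $V$. So by \eqref{eq:norm} we can arrange that more than $|P_j^-|+D$ walls lie below $V_{j+1}$. One of them lies in $P_j^+$. It follows that there is a wall between $V_j$ and $V_{j+1}$, that $V_{j+1}\in P_j^+$, and that $P_{j+1}^+\subset P_j^+$. In particular, deleting any of the $V_j$ from $P$ leaves an admissible set.

For $0\leq j\leq m$, let $\Sigma_j$ be the convex hull of the unit vectors in the directions of
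$$x_U^{P\setminus S},\qquad S\subset\{V_{j+1},\dots,V_m\},\quad U\in\bigl(P_m^+\cup\{V_{j+1},\dots,V_m\}\bigr)\setminus S .$$
Let $x=x_U^{P\setminus S}$ be one of these vectors, with $j\geq1$. By \eqref{eq:delete},
$$x=Z_{P\setminus S}(V_j,U)\,x_{V_j}^P+x_U^{P\setminus(S\cup\{V_j\})},$$
and both summands are positive multiples of points of $\Sigma_{j-1}$. On the other hand $x=T_{P\setminus P_j^+}\,x_U^{P_j^+\setminus S}$. Since $V_j$ is below all of $P_j^+$, Lemma \ref{lem:positive} and \eqref{eq:norm} give
$$\|x\|\lesssim\|T_{P_j^-}\|\max_{W\in P_j^+\setminus S}Z_{P\setminus S}(W,U)\lesssim\|x_{V_j}^P\|\,Z_{P\setminus S}(V_j,U).$$
So the first summand has norm at least $c\|x\|$, where $c\in(0,1)$ depends only on $B$ and $D$. The norm is additive on non-negative vectors, and therefore
$$\Sigma_j\subset c\,\frac{x_{V_j}^P}{\|x_{V_j}^P\|}+(1-c)\Sigma_{j-1}.$$
Hence $\Sigma_m$ has diameter at most $2(1-c)^m$.

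In \eqref{eq:expand}, the terms with $U\notin P_m^+$ have sum bounded independently of $n$, while $\|T_{P_n}\|\to\infty$. The other vectors $x_U^P$ have directions in $\Sigma_m$. By \eqref{eq:norm}, every limit of $T_{P_n}/\|T_{P_n}\|$ is within $O((1-c)^m)$ of a matrix of rank at most one. As $m$ is arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:abc}
The projectivization of $\rho$ is faithful. Moreover $\rho$ preserves a cone as in Proposition \ref{prop:criterion} and satisfies conditions (a), (b) and (c).
\end{proposition}

\begin{proof}
For $g\neq1$ the set $\Sep(1,g)$ is non-empty, so $\|\rho(g)u\|>\|u\|$ by \eqref{eq:expand}. Thus $\rho(g)\neq\pm1$. Let $O$ be the open cone of vectors with positive coordinates on which all $\alpha_i$ are positive. It contains $u$ and is $\sigma$-invariant. By \eqref{eq:expand}, $\rho(G)O$ lies in the positive orthant, and we take $\mathcal C$ to be its convex hull. Ampleness gives $|\Sep(1,g)|\to\infty$, so (a) follows from \eqref{eq:norm}.

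Let $\xi\neq\zeta$ and $\eta=\dist_\infty(\xi,\zeta)/5$. Call a wall \emph{small} if its far side has $\dist_\infty$-diameter less than $\eta$. By Lemma \ref{lem:small}, the number $D$ of other walls is finite. Take $x$ and $y$ within $\eta$ of $\xi$ and $\zeta$. Let $P^-$ and $P^+$ be the sets of small walls in $\Sep(x,1)$ and $\Sep(1,y)$. Far sides of walls in $P^-$ are disjoint from far sides of walls in $P^+$, so $(P^-,P^+)$ is a $D$-break of $\Sep(x,y)$. Also $T(x,1)$ and $T(1,y)$ are obtained from $T_{P^-}$ and $T_{P^+}$ by multiplying on one side by at most $D$ reflections. Since $\|T(x,y)\|=|x^{-1}y|$, Lemma \ref{lem:multiply} gives (b).

Finally, let $g_n$ converge to a conical point, and take $h_m$ as in the definition. Apply the last paragraph to $x=h_m^{-1}$ and $y=h_m^{-1}g_n$, and translate by $h_m$. For each large $m$ and all sufficiently large $n$, this gives a $D$-break of $\Sep(1,g_n)$ with $|P^-|$ within $D$ of $|\Sep(1,h_m)|$. Here $D$ is independent of $m$, so Lemma \ref{lem:rank} gives (c).
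\end{proof}

\section{Analysis of the cusp groups}\label{sec:cusps}

We now choose the marked pairs. Take one flat $F$, containing $1$, from each orbit, and let $\omega_0,\dots,\omega_k$ be its preferred slopes. Choose a cut $W_i$ of slope $\omega_i$ and an element $\beta_i\in A_F$ with $\omega_i(\beta_i)$ large and positive. Mark the orbits of the ordered pairs $(W_i,\beta_iW_i)$.

These pairs are nested by Lemma \ref{lem:flat}. Moreover, $F$ is the only flat cut by both $W_i$ and $\beta_iW_i$. Indeed, if both cut $F'\neq F$, both boundaries would come uniformly close to $F'$. By (R2) their projections to $F$ would be a bounded distance apart, which fails when $\omega_i(\beta_i)$ is large.

\begin{lemma}\label{lem:weights}
If $R$ and $\tau$ are large enough, then $\rho$ satisfies condition (d) of Proposition \ref{prop:criterion}.
\end{lemma}

\begin{proof}
Let $A$ be a finite-index subgroup of $A_F\cap N$ which preserves both sides of each wall dense at $F$. It has the same weights as $A_F$. For $\gamma\in A$, let $\hat\gamma$ choose the large side of each shallow wall, and the side containing $\gamma$ of every other wall. Each side of the second kind contains a half-space of $A$, so it meets every large side. Any two large sides meet as well. Hence $\hat\gamma$ is an orientation. With $J=T(1,\hat1)$, Lemma \ref{lem:cocycle} gives
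$$\rho(\gamma)=J\,T(\hat1,\hat\gamma)\,J^{-1},$$
and $\Sep(\hat1,\hat\gamma)$ is the set of cuts of $F$ in $\Sep(1,\gamma)$.

Cuts with non-proportional slopes cross. Therefore $T(\hat1,\hat\gamma)$ is a commuting product of matrices $\gamma_\omega$, one for each pair $\pm\omega$ of slopes of cuts, where $\gamma_\omega$ is the product over the cuts of slope $\omega$. Each map $\gamma\mapsto\gamma_\omega$ is a homomorphism by Lemma \ref{lem:cocycle}. Let $\R^d_\omega$ be the span of the $v_W$ for cuts $W$ of slope $\omega$. These subspaces are independent, because crossing walls have different colors. The matrix $\gamma_\omega$ acts trivially on $\R^d/\R^d_\omega$ and on the other subspaces $\R^d_{\omega'}$. So the non-zero weights of $\rho|_A$ are those of the representations $\gamma\mapsto\gamma_\omega$, taken together. By $(*)$, $\gamma_\omega$ is bounded for $\gamma\in\ker\omega$, so its weights are multiples of $\omega$. Let $t(\omega)\omega$ be the largest. The smallest is then $-t(-\omega)\omega$.

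Fix $\gamma\in A$ with $\omega(\gamma)>0$, and let $P_n$ be the set of cuts of slope $\omega$ in $\Sep(1,\gamma^n)$. For large $n$, each of them has $1$ on the side containing the points where $\omega$ is very negative. A wall between two of them is again a cut of slope $\omega$, so $P_n$ is convex. In $P_n$ we have $W<W'$ whenever the position of $W'$ exceeds that of $W$ by more than $2C$. By $(*)$ there is $D$ such that $P_n$ has a $D$-break at every position. By Lemma \ref{lem:rank}, any limit $T$ of $\gamma_\omega^n/\|\gamma_\omega^n\|$ has rank one. Lemma \ref{lem:multiply}, applied in the middle of $P_{2n}$, gives $\|\gamma_\omega^{2n}\|\gtrsim\|\gamma_\omega^n\|^2$, so $T^2\neq0$. Thus some power of $\gamma_\omega$, and hence $\gamma_\omega$ itself, has a simple eigenvalue whose modulus exceeds that of all the others. The weight $t(\omega)\omega$ therefore has multiplicity one.

Next we bound $t(\omega_i)$ from below. Take $\gamma=\beta_i^q\in A$ with $q>0$. All but boundedly many of the walls $\beta_i^jW_i$ with $0\leq j\leq nq$ lie in $P_n$, and consecutive ones form marked pairs. By \eqref{eq:delete} and Lemma \ref{lem:positive}, the function $Z_{P_n}$ is supermultiplicative along chains and is at least $\tau$ on marked pairs. Hence
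\begin{equation}\label{eq:lower}
t(\omega_i)\geq\frac{\log\tau}{\omega_i(\beta_i)}.
\end{equation}

Now suppose that $\omega$ is not preferred. No pair $W<W'$ in $P_n$ is marked: a marked pair cuts only one flat, and it is ordered there in the direction of a preferred slope. So if $B(W,W')=\tau$, the two walls are not close. By $(*)$ the position then increases by at least $R/C_1-1$ from $W$ to $W'$, provided $R$ is large. Between any two terms of a chain the position decreases by at most $2C$. For large $R$, a chain in $P_n$ therefore has at most $2C_1n\omega(\gamma)/R+O(1)$ steps with $B=\tau$. On its other steps $|B|\leq8$. There are at most $2^{|P_n|}$ chains, and $|P_n|\leq C_1n\omega(\gamma)+O(1)$. Letting $n\to\infty$ in \eqref{eq:expand}, we obtain
\begin{equation}\label{eq:upper}
t(\omega)\leq C_1\log16+\frac{2C_1}{R}\log\tau .
\end{equation}

By \eqref{eq:lower}, the simplex with vertices $t(\omega_i)\omega_i$ contains the ball of radius $r\log\tau$ about the origin, where $r>0$ is independent of $R$ and $\tau$. Choose $R$, and then $\tau$, so that the right side of \eqref{eq:upper} is less than $r\log\tau$ for each of the finitely many orbits of flats. A weight which is not a vertex then lies in the open ball, or strictly between the origin and a vertex. In either case it is interior to the simplex.
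\end{proof}

\section{Walls from arithmetic manifolds and cube complexes}\label{sec:existence}

It remains to find ample wall systems. We first reduce this to two simpler properties.

\begin{definition}
The group $G$ has \emph{enough walls} if the following hold.
\begin{enumerate}
\item There is a wall system $\W_0$ such that, for each conical point $\xi$, infinitely many walls of $\W_0$ have a far side containing all vertices sufficiently near $\xi$.
\item For every flat $F$ and every slope $\omega$, some wall is a cut of $F$ of slope $\omega$.
\end{enumerate}
\end{definition}

A wall added for the sake of one flat may meet other flats in new directions. The next lemma removes these.

\begin{lemma}[Isolating a cut]\label{lem:isolate}
If $F$ has a cut of slope $\omega$, then it has one, $W$, such that $L_{F'}(W)$ is $0$ or $E_{F'}$ at every flat $F'$ outside the orbit of $F$ under the stabilizer of $W$.
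\end{lemma}

\begin{proof}
Let $W$ be a cut with stabilizer $K$. By (R3), only finitely many $K$-orbits of flats violate the conclusion. Let $F'$ be such a flat. Theorem \ref{thm:MP} gives a quasiconvex group $K^+=K*_{K\cap\Gamma_{F'}}\Gamma'$, with $\Gamma'$ of finite index in $\Gamma_{F'}$. Partition $G$ according to the parity of the number of walls $gW$, for $g\in K^+/K$, which separate a vertex from $1$. This partition $W^+$ is $K^+$-invariant, and $\partial W^+\subset K^+\partial W$.

Consider the Bass--Serre tree of $K^+$. The infinite torsion-free group $K\cap A_F$ fixes the vertex $K$. None of its non-trivial elements fixes an adjacent edge, since $F'\notin KF$ and distinct cusp groups have finite intersection. So each of them fixes only that vertex. It follows that the abelian group $K^+\cap A_F$ fixes the vertex too, and hence equals $K\cap A_F$. It also follows that $gKg^{-1}\cap A_F$ is trivial for $g\in K^+\setminus K$.

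By the first conclusion, $K^+\partial W$ meets any given bounded neighborhood of $F$ within a bounded distance of $\ker\omega$. So for large $t$, each of the half-spaces $\{\omega>t\}$ and $\{\omega<-t\}$ of $F$ lies on a single side of every $gW$. By the second conclusion, $W$ is the only one of these walls which separates the two half-spaces. Thus $W^+$ is a wall, and it is a cut of slope $\omega$. By the description of parabolic subgroups in Theorem \ref{thm:MP}, it has fewer orbits of offending flats. We conclude by induction.
\end{proof}

\begin{theorem}\label{thm:ample}
If $G$ has enough walls and its cusp groups are simplicial, then $G$ has an ample wall system.
\end{theorem}

\begin{proof}
Add to $\W_0$ the walls cutting off a single vertex. For one flat $F$ in each orbit, list finitely many slopes as follows. Take the normalized rational functionals of Definition \ref{def:simplicial}, which will be the preferred slopes. For all $W,W'\in\W_0$, take also a basis of the annihilator of $L_F(W)+L_F(W')$. Let $\W$ be obtained from $\W_0$ by adding, for each listed slope, the orbit of a cut given by Lemma \ref{lem:isolate}. At any flat, each new wall has direction zero, is dense, or is itself a cut. Hence for all $W,W'\in\W$ and all $F$, the annihilator of $L_F(W)+L_F(W')$ is spanned by slopes of cuts in $\W$.

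Only condition (2) of Definition \ref{def:ample} needs proof. Let $W_n,W_n'$ be walls whose distance tends to infinity. We show that the number of walls between them is unbounded, passing to subsequences freely.

Suppose first that there are flats on which the distance between the projections of $\partial W_n$ and $\partial W_n'$ tends to infinity. After translating, we may assume that the flat $F$ and both directions are fixed. By Lemma \ref{lem:flat}, the projections are uniformly close to affine subspaces $L_n$ and $L_n'$, whose distance tends to infinity. So there is a cut $U\in\W$ whose slope $\omega$ is constant on $L_n$ and on $L_n'$, with $\omega(L_n')-\omega(L_n)\to\infty$. One side of $W_n$ lies in $\{\omega\circ\pr_F\leq\omega(L_n)+C\}$, and one side of $W_n'$ lies in $\{\omega\circ\pr_F\geq\omega(L_n')-C\}$. The $A_F$-translates of $U$ with positions well inside this gap lie between $W_n$ and $W_n'$, and their number tends to infinity.

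Otherwise the distance between the two projections is bounded, uniformly in $n$ and $F$. Let $c_n$ be a shortest geodesic from $\partial W_n$ to $\partial W_n'$, with endpoints $x_n$ and $x_n'$. Fix $F$, and put $a=\pr_Fx_n$ and $a'=\pr_Fx_n'$. By (R2) and (R3), each point of $\pr_F(\partial W_n)$ is uniformly close to $a$ or to $\partial W_n$. In both cases it is within $\dist(x_n,a)+O(1)$ of $\partial W_n$. The same holds for $W_n'$, and so
$$\dist(x_n,x_n')\leq\dist(x_n,a)+\dist(a',x_n')+O(1).$$
If $\dist(a,a')\geq\delta$, then $c_n$ passes near $a$ and $a'$, and this inequality bounds $\dist(a,a')$. By (R2), the projections of $c_n$ to all flats are uniformly bounded.

Translate a middle vertex of $c_n$ to $1$. By (R1) there is a transient vertex of $c_n$ at bounded distance from it. By (R4), $x_n$ and $x_n'$ converge to distinct conical points $\xi$ and $\zeta$. By Lemma \ref{lem:small}, the far sides of $W_n$ and $W_n'$ shrink to these points. Infinitely many walls of $\W_0$ have a far side containing all vertices near $\xi$, and by Lemma \ref{lem:small} all but finitely many of these far sides miss a neighborhood of $\zeta$. Each such wall lies between $W_n$ and $W_n'$ for all large $n$.
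\end{proof}

For arithmetic lattices, totally geodesic hypersurfaces supply the walls, as they do in \cite{BW}.

\begin{lemma}\label{lem:arithmetic}
A non-uniform arithmetic lattice in $\PO(n,1)$, $n\geq3$, has enough walls.
\end{lemma}

\begin{proof}
The lattice is commensurable with the integral isometry group of a rational quadratic form. The rational hyperplanes are dense among the hyperplanes of $\mathbb H^n$, and each covers a properly immersed hypersurface of finite volume. Each therefore defines a wall, by partitioning a generic orbit. Rational hyperplanes through a parabolic point give cuts of all slopes.

There is a compact set in $\mathbb H^n$ whose translates are visited at arbitrarily late times by every ray ending at a conical point. By compactness, we can choose finitely many rational hyperplanes such that every ray starting in this set crosses one of them transversely within time one. Their orbits form $\W_0$.
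\end{proof}

In a cube complex the cuts will be staircases made from pieces of hyperplanes. We check that they are quasiconvex by a local-to-global argument of the usual kind.

\begin{lemma}\label{lem:local}
Let $Y$ be a graph satisfying (R1) with an integer $\delta\geq1$. Let $\Delta$ be a connected subgraph such that any two of its vertices at distance at most $16\delta$ in $Y$ are joined by a geodesic of $Y$ lying in $\Delta$. Then the transient vertices of any geodesic with endpoints in $\Delta$ lie within $2\delta$ of $\Delta$.
\end{lemma}

\begin{proof}
Let $c$ be a shortest path in $\Delta$, and let $m$ be a transient vertex of a geodesic with the same endpoints. We prove that $m$ is within $2\delta$ of $c$ by induction on the length of $c$. If this length is at most $16\delta$, then $c$ is a geodesic and (R1) applies. Otherwise, splitting $c$ in two shows that $m$ is within $3\delta$ of a vertex $v$ of $c$.

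The subpath $c_0$ of radius $8\delta$ about $v$ is a geodesic. The rest of $c$ consists of at most two shorter paths, which are at distance at least $8\delta$ from $v$ in $\Delta$, and hence in $Y$. Applying (R1) twice and then the inductive hypothesis, we see that $m$ is within $2\delta$ of $c_0$ or within $4\delta$ of one of those paths. The latter is impossible, since $3\delta+4\delta<8\delta$.
\end{proof}

\begin{lemma}[Staircases]\label{lem:stairs}
Suppose that $G$ is QCERF and that a finite-index subgroup $G_1$ acts geometrically on a CAT(0) cube complex $X$. Then $G$ has enough walls.
\end{lemma}

\begin{proof}
Fix a $G_1$-equivariant quasi-isometry $\pi:G\to X^{(0)}$. Hyperplane stabilizers are undistorted. So each hyperplane which separates $\pi(G)$ pulls back to a wall, and boundedly many hyperplanes give the same wall. Let $\W_0$ consist of the $G$-translates of these walls.

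Let $g_n$ converge to a conical point $\xi$. Along a subsequence, combinatorial geodesics from $\pi(1)$ to $\pi(g_n)$ converge to a ray. The hyperplanes crossing this ray give infinitely many walls with $\xi$ in the closure of the far side. Only finitely many walls of $\W_0$ have $\xi\in\overline{\partial W}$. Otherwise, translating them by the elements $h_m^{-1}$ in the definition of a conical point would give arbitrarily many walls whose boundaries have $\dist_\infty$-diameter bounded below, contrary to Lemma \ref{lem:small}. If $\xi\notin\overline{\partial W}$, then by (R5) all vertices near $\xi$ lie on one side of $W$. This proves the first condition.

Now fix $F$, of rank $k$, and a slope $\omega$. We may assume that $1\in F$. Put $A=A_F\cap G_1$. For $1\neq\gamma\in A$, the number of hyperplanes separating $\pi(1)$ from $\pi(\gamma^n)$ is unbounded. Dense walls, shallow walls, and cuts whose slope vanishes on $\gamma$ account for boundedly many of them. Hence there are hyperplanes $H_1,\dots,H_k$ which cut $F$ with linearly independent slopes $\epsilon_1,\dots,\epsilon_k$. They cross pairwise. Co-orient $H_i$ by $\epsilon_i$, and let $K_i\leq G_1$ be the stabilizer of the co-oriented hyperplane.

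Let $Y$ be the $1$-skeleton of the cubical subdivision of $X$, with its constant $\delta$, and measure distances in $Y$. By Theorem \ref{thm:separable}, there is a finite-index subgroup $G_2\leq G_1$ such that for $g\in G_2$:
\begin{enumerate}
\item[(i)] if $gH_j$ is within $16\delta$ of $H_i$, then $g\in K_iK_j$;
\item[(ii)] if $gH_i$ cuts $F$, then $g\in AK_i$.
\end{enumerate}
Indeed, each condition asks $G_2$ to avoid finitely many double cosets which do not contain $1$. Let $\mathcal H=\bigcup_iG_2H_i$. By (i), the co-orientations extend equivariantly to $\mathcal H$, and two distinct members of $\mathcal H$ either cross or are more than $16\delta$ apart.

For a vertex $x$ of $X$, let $b_i(x)$ be the signed number of $G_2$-translates of $H_i$ separating $\pi(1)$ from $x$. Then $b_i(gx)=b_i(x)+\chi_i(g)$ for a homomorphism $\chi_i:G_2\to\Z$. By (ii), $\chi_i$ is a positive multiple of $\epsilon_i$ on $A\cap G_2$. Choose integers $m_i$ so that $\chi=\sum m_i\chi_i$ is a positive multiple of $\omega$ there, and put $b=\sum m_ib_i$.

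The \emph{chamber} of a vertex is the intersection of all closed half-spaces which contain it and are bounded by members of $\mathcal H$. A \emph{cell} is a non-empty intersection of the chamber of a vertex where $b>0$ with the chamber of a vertex where $b\leq0$. Cells are convex subcomplexes of the subdivision. The function $b$ is bounded near their union, so $\ker\chi$ acts cocompactly on that union. Each component $\Delta$ of the union therefore has a cocompact stabilizer.

We claim that two cells within $16\delta$ of each other intersect. If a cell is disjoint from a convex subcomplex, then so is one of its defining half-spaces. To see this, take a shortest edge path from the cell to the subcomplex. Its first edge leaves a defining half-space, and the hyperplane of the subdivision dual to that edge separates the two sets. Applying this observation twice to two disjoint cells, we find disjoint defining half-spaces containing them. Their boundaries are disjoint members of $\mathcal H$, so they are more than $16\delta$ apart. This proves the claim.

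If $x$ and $y$ are vertices of two cells with a common vertex $z$, the median of $x,y,z$ lies in both cells and on a geodesic from $x$ to $y$. Thus Lemma \ref{lem:local} applies to each component $\Delta$, and its stabilizer is quasiconvex by (R3).

Consider the edges of $X$ which join $\{b>0\}$ to $\{b\leq0\}$. The midpoint of each lies in a cell. A square has an even number of such edges, and the corresponding cells all contain its center. So the edges whose midpoints lie in a given $\Delta$ form a cocycle modulo two. Since $X$ is simply connected, this cocycle is the coboundary of a partition of $X^{(0)}$.

On $F$, the function $b\circ\pi$ differs by a bounded amount from a positive multiple of $\omega$. For large $t$, the image of each of the half-spaces $\{\omega>t\}$ and $\{\omega<-t\}$ of $F$ can therefore be connected by paths avoiding all cells. A path from one image to the other changes the sign of $b-\frac12$ an odd number of times, so the partition of some $\Delta$ separates them. Its pullback to $G$ is a cut of slope $\omega$.
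\end{proof}

\section{Producing convex cocompact representations}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $G$ be hyperbolic relative to virtually abelian subgroups of rank at least two, and not itself virtually abelian. Suppose that $G$ is virtually compact special, or is a non-uniform arithmetic lattice in $\PO(n,1)$ with $n\geq3$. The following are equivalent.
\begin{enumerate}
\item $G$ is isomorphic to a convex cocompact subgroup of $\PGL(d,\R)$ for some $d$.
\item The same holds with a subgroup of $\PGL(d,\Z)$.
\item Every cusp group of $G$ is simplicial.
\end{enumerate}
These conditions always hold for some finite-index subgroup of $G$.
\end{theorem}

\begin{proof}
Clearly (2) implies (1), and (1) implies (3) by Lemma \ref{lem:necessary}. Assume (3). The group $G$ is QCERF by Theorem \ref{thm:separable}, and it has enough walls by Lemma \ref{lem:arithmetic} or Lemma \ref{lem:stairs}. Theorem \ref{thm:ample} gives an ample wall system. Let $\rho:G\to\GL(d,\Z)$ be the representation of Section \ref{sec:reflection}, with the parameters of Section \ref{sec:cusps}. By Proposition \ref{prop:abc} and Lemma \ref{lem:weights}, it is projectively faithful and satisfies the hypotheses of Proposition \ref{prop:criterion}. This proves (2).

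The subgroups $A_F$ are separable and fall into finitely many conjugacy classes. So some normal subgroup of finite index meets each $\Gamma_F$ inside $A_F$. Its cusp groups are abelian, and hence simplicial.
\end{proof}

\begin{corollary}\label{cor:three}
Let $M$ be a closed orientable irreducible $3$-manifold which is not geometric. Then $\pi_1M$ is isomorphic to a convex cocompact subgroup of some $\PGL(d,\R)$ if and only if every piece of the geometric decomposition of $M$ is hyperbolic.
\end{corollary}

\begin{proof}
Necessity is the theorem of Islam and Zimmer \cite{IZ3}. Suppose that all pieces are hyperbolic. Then $\pi_1M$ is hyperbolic relative to the groups of the decomposing tori and Klein bottles \cite{Dahmani}. Their linear holonomy is trivial or is generated by a reflection, so they are simplicial. Tidmore \cite{Tidmore}, building on \cite{Wise}, proved that a mixed $3$-manifold has virtually compact special fundamental group if and only if it is chargeless. This is a condition on the Seifert pieces, and a finite cover of $M$ has none. So Theorem \ref{thm:main} applies.
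\end{proof}

\begin{corollary}\label{cor:examples}
Each of the following is isomorphic to a convex cocompact subgroup of some $\PGL(d,\Z)$:
\begin{enumerate}
\item the fundamental group of a finite-volume hyperbolic $3$-manifold;
\item the fundamental group of a non-compact arithmetic hyperbolic $n$-manifold with torus cusps, for any $n\geq3$;
\item a non-abelian limit group.
\end{enumerate}
\end{corollary}

\begin{proof}
The groups in (1) and (3) are virtually compact special \cite{Wise}. Limit groups are hyperbolic relative to their maximal abelian subgroups of rank at least two \cite{Dahmani}. In every case the cusp groups are abelian or are Klein bottle groups.
\end{proof}

By the general theory in \cite{DGK}, each manifold in these corollaries with convex cocompact fundamental group is homotopy equivalent to a compact properly convex projective manifold with strictly convex boundary. The representations are quasi-isometric embeddings, and all nearby representations are again convex cocompact.

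The condition on cusps is a real restriction. The reflection group of the right-angled ideal octahedron has cusp groups containing a half-turn, which preserves no triangle. It is therefore not convex cocompact in any dimension, although its torsion-free subgroups of finite index are.

\section{Further questions}

The dimension $d$ is the number of colors, and it depends on several applications of separability. It would be interesting to know the least $d$ for a given $3$-manifold with hyperbolic pieces, and whether a single $d$ works for all of them after passing to finite covers. The case $d=4$ is the virtual form of the question of Ballas, Danciger, and Lee.

The proof applies to any QCERF group with enough walls and simplicial cusp groups. Natural candidates are the fundamental groups of closed manifolds obtained by gluing arithmetic hyperbolic $n$-manifolds along their cusp tori. We have not verified the hypotheses for these groups when $n>3$.

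Finally, the cusp groups enter the representation mainly through Lemma \ref{lem:weights}. One may ask whether a virtually compact special group which is hyperbolic relative to arbitrary convex cocompact subgroups is always virtually convex cocompact.

\end{document}
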